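\documentclass[11pt]{amsart}
\usepackage[margin=2.45cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{prop}[Theorem]{Proposition}
\newtheorem{corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\hg}{\hat g}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\dbar}{\bar\partial}

\title{The Transverse Entropy Functional and Type I Ancient Ricci Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the complete Type I ancient solutions of the Ricci flow with non-negative curvature operator, in every dimension and with no non-collapsing hypothesis. The universal cover is a product of a Euclidean space, shrinking symmetric spaces, and members of an $m$-parameter family of collapsed solutions on $S^{2m+1}$, which we construct. We attach a Reeb field to a collapsed solution, and use a transverse entropy functional to find a Sasaki-Ricci soliton at time $-\infty$. We then show that the sign of the curvature operator suppresses the unstable modes of this soliton.
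\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

A solution of the Ricci flow $\partial_t g=-2\Ric$ is \emph{ancient} if it is defined on $(-\infty,0]$. We say that it is of \emph{Type I} if it is complete and $|\Rm|\le C/(1-t)$. Type I solutions with non-negative curvature operator are well understood when they are $\kappa$-non-collapsed. Extending the two-dimensional result of Hamilton \cite{Ham95}, Ni \cite{Ni} proved that a closed non-collapsed Type I solution with positive curvature operator is a shrinking space form. Brendle, Huisken and Sinestrari \cite{BHS} observed that non-collapsing is automatic in even dimensions. The non-compact case was treated in dimension three by Hallgren \cite{Hall} and Zhang \cite{Zh}. Finally, Li \cite{Li1} and Lynch and Royo Abrego \cite{LRA} showed that every non-collapsed Type I solution which is weakly PIC2 is locally symmetric.

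Bakas, Kong and Ni \cite{BKN} took up the question of whether non-collapsing can be dropped from Ni's theorem. They showed that it cannot, by finding a collapsed Type I solution with positive curvature operator among the Berger metrics on $S^{2m+1}$. Many other Type I solutions are known on torus bundles over Einstein manifolds \cite{LW}, and there are collapsed positively curved solutions of Type II; see \cite{BKN,BBLL} and the references therein. What the Type I solutions with non-negative curvature operator are, once collapsing is allowed, has remained open. One difficulty is that Perelman's entropy is unbounded, so it does not produce an asymptotic soliton. Methods which start from a smooth compact asymptotic soliton, such as \cite{Li2}, are therefore not available.

Collins \cite{Col} met a similar difficulty for the Sasaki-Ricci flow, where the leaf space of the Reeb field need not be Hausdorff. His idea was to restrict Perelman's functional to basic functions on the total space, and to normalize it by the transverse dimension (see also He \cite{He}). In this paper we apply this idea to the Ricci flow itself, where no foliation is given in advance, and obtain a complete classification.

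Let $\Delta_m=\{w\in\R_{>0}^{m+1}:\sum w_j=1\}$. For $w\in\Delta_m$, let $\xi_w$ be the vector field on $S^{2m+1}\subset\C^{m+1}$ whose flow is $z_j\mapsto e^{\sqrt{-1}w_js}z_j$. It is the Reeb field of a Sasaki-Ricci soliton, whose transverse metric we denote by $\hg_w$ (see \S2). Two Ricci flows are \emph{equivalent} if they agree, where both are defined, after a diffeomorphism, a parabolic rescaling and a time translation. We prove:

\begin{Theorem}\label{exist}
For each $m\ge1$ and $w\in\Delta_m$ there is a $T^{m+1}$-invariant Type I ancient solution $g_w(t)$ on $S^{2m+1}$ with positive curvature operator and the following behavior as $t\to-\infty$. The length of $\xi_w$ tends to $1$, and the transverse metrics $|t|^{-1}g_w^T(t)$ converge to $\hg_w$ modulo diffeomorphisms preserving $\xi_w$. The solutions $g_w$ and $g_{w'}$ are equivalent if and only if $w'$ is a permutation of $w$.
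\end{Theorem}

\begin{Theorem}\label{class}
Every simply connected Type I ancient solution with non-negative curvature operator is a Riemannian product, each factor of which is a Euclidean space, a shrinking irreducible symmetric space of compact type, or equivalent to one of the solutions $g_w$.
\end{Theorem}

In particular, a simply connected Type I solution with positive curvature operator is either a shrinking round sphere or equivalent to some $g_w$. The solution of Bakas, Kong and Ni is the one with equal weights.

In \S2 we collect the results we quote, and reduce the problem to collapsed solutions on odd dimensional spheres. In \S3 we show that such a solution has a nowhere vanishing Killing field whose length is $|t|^{o(1)}$. In \S4 we introduce the transverse entropy of this field, and use it to show that the solution is close to some $\hg_w$ along a sequence of times.

The soliton $\hg_w$ need not be stable under the Ricci flow once non-K\"ahler deformations are allowed. Even the Fubini-Study metric is unstable when $m\ge2$ \cite{Kr}. In \S5 we show that every neutral or unstable mode, other than time translation and diffeomorphisms, is incompatible at first order with non-negativity of the curvature operator. In \S6 we convert this into a nonlinear estimate and prove both theorems. A vanishing lemma is proved in the appendix.

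\section{Background}

\subsection{Killing flows and basic tensors}
Let $\xi$ be a nowhere vanishing Killing field on a closed manifold $M$, and let $Q=TM/\R\xi$. A \emph{basic} tensor is a $\xi$-invariant section of a tensor bundle of $Q$. A \emph{connection form} is a $\xi$-invariant $1$-form $\theta$ with $\theta(\xi)=1$. An invariant metric has the form $g=g^T+|\xi|^2\theta^2$ with $g^T$ basic. Its \emph{transverse volume} is $\int_M|\xi|^{-1}d\mu_g$, which depends only on $g^T$.

The operators of $g^T$ act on basic tensors as they do on the local leaf spaces. A transversely elliptic or parabolic operator becomes elliptic or parabolic on $M$ after adding the square of the Lie derivative along $\xi$, which annihilates basic tensors. The usual analytic theory therefore applies; compare the appendix of \cite{Col}. For the transverse Hodge theorem, $\partial\dbar$-lemma and Kodaira vanishing theorem we refer to \cite{ElK}. If $M=S^{2m+1}$, the Gysin sequence of an isometric flow \cite{Tond} gives
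\begin{equation}\label{gysin}
H_B^*(M)=\R[d\theta]/(d\theta)^{m+1}.
\end{equation}
In particular $I(\xi)=\int_M\theta\wedge(d\theta)^m$, which does not depend on $\theta$, is non-zero.

\subsection{Sasaki-Ricci solitons on spheres}
A \emph{transverse soliton} is a transverse metric $\hg$ with a basic function $f$ such that
\begin{equation}\label{soliton}
\Ric(\hg)+\nabla^2f=\tfrac12\hg .
\end{equation}
It is a \emph{Sasaki-Ricci soliton} if $\hg$ is K\"ahler, and its K\"ahler form is a positive multiple of $d\theta$ for some connection form $\theta$.

\begin{Theorem}\label{HS}
For each $w\in\Delta_m$, the sphere $(S^{2m+1},\xi_w)$, with the transverse holomorphic structure induced from $\C^{m+1}$, carries a $T^{m+1}$-invariant Sasaki-Ricci soliton $(\hg_w,\theta_w,f_w)$. It is unique up to isomorphism, and locally it depends smoothly on $w$. Every Sasaki-Ricci soliton with positive transverse bisectional curvature on a closed simply connected manifold is isomorphic to one of these, after scaling the Reeb field.
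\end{Theorem}

Existence is due to Futaki, Ono and Wang \cite{FOW}. The smooth dependence and the last statement are due to He and Sun \cite{HS}. Uniqueness holds because a soliton is invariant under a maximal torus \cite{Pet}, and the resulting real Monge-Amp\`ere equation has a unique solution up to translation \cite{BB}.

\begin{Lemma}\label{kahler}
A transverse soliton on $S^{2m+1}$ with non-negative curvature operator is isomorphic to some $\hg_w$, after scaling $\xi$. Each $\hg_w$ has holonomy $U(m)$, and its curvature operator is positive on $\Lambda^{1,1}$.
\end{Lemma}
\begin{proof}
By Hamilton's strong maximum principle \cite{Ham86}, the rank of $\Ric$ is constant, and the image of the curvature operator is the holonomy algebra. At a maximum of $f$ we have $\Ric\ge\frac12\hg$, so $\Ric>0$ everywhere. Choose $\theta$ with $d\theta$ harmonic. By the Bochner formula $d\theta$ is parallel. By (\ref{gysin}) it is non-degenerate, and every parallel basic $2$-form is a multiple of it. Hence $\hg$ is K\"ahler, with K\"ahler form proportional to $d\theta$. The local de Rham factors are globally defined because the sphere is simply connected. Each of them carries a parallel $2$-form, so there is only one.

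By Berger's theorem, either the holonomy is $U(m)$ or $\hg$ is locally symmetric. In the second case the sphere is a homogeneous circle bundle over a compact Hermitian symmetric space. The base has the integral cohomology ring of $\mathbb{CP}^m$, so it is $\mathbb{CP}^m$. In both cases the curvature operator is positive on $\Lambda^{1,1}$, and Theorem~\ref{HS} applies.

The set of $w$ for which the curvature operator of $\hg_w$ is positive on $\Lambda^{1,1}$ is open and contains the barycenter. It is closed by what we have just proved, so it is all of $\Delta_m$.
\end{proof}

Fix $w$ and $\alpha\in(0,1)$, and drop the subscript $w$. Let $X$ be the space of triples $h=(H,\beta,a)$ consisting of a basic symmetric $2$-tensor, a basic $1$-form and a basic function, all of class $C^{2,\alpha}$. For small $h$ and $\ell>0$ we set
\begin{equation}\label{KK}
g_{h,\ell}=\hg+H+(1+a)(\ell\theta+\beta)^2 .
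\end{equation}
Let $\bar a$ be the mean of $a$ with respect to $e^{-f}d\mu$. We identify it with $(0,0,\bar a)\in X$, and write $h^\circ=h-\bar a$ and $\|h\|=\|h^\circ\|_{C^{2,\alpha}}+|\bar a|$.

\subsection{Collapsing}
We need two results on collapsing with bounded curvature.

\begin{Theorem}[Petrunin-Tuschmann \cite{PT}]\label{PT}
Given $n$ and $\delta>0$, there is an $i_0>0$ such that every closed simply connected $n$-manifold with finite $\pi_2$, $\Ric\ge\delta$ and $\sec\le1$ has injectivity radius at least $i_0$.
\end{Theorem}

\begin{Theorem}[Fukaya \cite{Fu}, Cheeger-Fukaya-Gromov \cite{CFG}, Rong \cite{Rong}]\label{CFG}
Let $g_i$ be metrics on a closed simply connected manifold. Suppose that the diameter and each $|\nabla^l\Rm|$ are uniformly bounded, and that $\Vol(g_i)\to0$. Along a subsequence there are effective actions of a torus $T^k$, $k\ge1$, and invariant metrics $g_i'$ such that $g_i'-g_i\to0$ in $C^l(g_i)$ for every $l$. Moreover, the lattice $\ker(\exp)$ has covolume at most $C\,\Vol(g_i)$ for the inner product $|Y(p)|^2+|\nabla Y(p)|^2$ of $g_i'$, at any point $p$.
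\end{Theorem}

The covolume is comparable to the volume of an orbit in the frame bundle, and these orbits are the fibers of Fukaya's almost Riemannian submersion onto a fixed manifold. We will also use that a torus acting smoothly on a sphere has an orbit of dimension at most one, which follows from Borel's formula \cite{Bor}.

\subsection{Type I ancient solutions}
Throughout, $\tau=-t$ and $v(t)=\tau^{-n/2}\Vol(g(t))$, where $n$ is the dimension.

\begin{Lemma}\label{reduce}
A simply connected Type I ancient solution with non-negative curvature operator is a product of a Euclidean space, shrinking irreducible symmetric spaces of compact type, and Type I solutions on odd dimensional spheres with positive curvature operator and $v(t)\to0$ as $t\to-\infty$.
\end{Lemma}
\begin{proof}
For $t\ll0$ the image of the curvature operator is the holonomy algebra, and is independent of $t$ \cite{Ham86}. The de Rham decomposition persists forward in time by uniqueness \cite{CZ}. Consider an irreducible factor which is neither flat nor symmetric. It is not Ricci flat. It is not quaternionic K\"ahler, since closed Einstein manifolds with non-negative curvature operator are locally symmetric \cite{Tach}. So its holonomy is $SO(n)$ or $U(n/2)$, and in either case its sectional curvature is positive.

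Suppose that $\mathrm{inj}(g(t_i))\ge c|t_i|^{1/2}$ for a sequence $t_i\to-\infty$. Perelman's non-collapsing theorem \cite{Per,KL}, applied from the times $t_i$, shows that the factor is $\kappa$-non-collapsed at all scales. It is then symmetric by \cite{Li1,LRA}, a contradiction. Such a bound on the injectivity radius holds if the factor is non-compact, by Gromoll and Meyer, or compact and even dimensional, by Klingenberg; see \cite{CE}. Hence the factor is compact and odd dimensional, with positive curvature operator, and it is a sphere by \cite{BW}. Since $\tau^{-1/2}\mathrm{inj}\to0$, Cheeger's estimate and (\ref{typeI}) below give $v\to0$.
\end{proof}

From now until the end of \S4, $g(t)$ is a solution of this last kind on $M=S^n$, where $n=2m+1$. Constants may depend on the solution, and $o(1)$ refers to $t\to-\infty$. Shi's estimates and Hamilton's distance distortion estimate \cite{Ham95} give, for $t\le-1$,
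\begin{equation}\label{typeI}
|\nabla^l\Rm|\le C_l\tau^{-1-l/2},\qquad \mathrm{diam}(g(t))\le C\tau^{1/2}.
\end{equation}
Thus $(M,\tau^{-1}g(t))$ is covered by a bounded number of balls on which the pull-back by the exponential map has bounded geometry. We record four consequences.

\begin{enumerate}
\item[(a)] Suppose that a tensor has bounded derivatives of all orders for $\tau^{-1}g(t)$, and that its mean square tends to zero. Then it tends to zero with all derivatives, by volume comparison and interpolation.
\item[(b)] Let $u$ be the solution of the conjugate heat equation which has mass one and is constant at a time $t_0\le-1$. Then for $t\le t_0$ we have $C^{-1}\le u\,\Vol(g(t))\le C$ and $|\nabla^l\log u|\le C_l\tau^{-l/2}$, with constants independent of $t_0$. This follows by chaining the local parabolic Harnack inequality.
\item[(c)] A Killing field $V$ satisfies $\nabla^2V=\Rm*V$. Hence $\sup|V|$ is comparable to $|V(p)|+\tau^{1/2}|\nabla V(p)|$ for any $p$, and it controls all the derivatives of $V$.
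\item[(d)] If $t_i\to-\infty$, the flows $|t_i|^{-1}g(|t_i|t)$ subconverge to a Ricci flow on a connected \'etale groupoid with compact orbit space \cite{Lott1}. We call this a \emph{blow-down}. Tensors with bounded derivatives subconverge to invariant tensors, and the weak and strong maximum principles hold in the limit.
\end{enumerate}

\section{Collapsing and the Reeb Field}

By forward and backward uniqueness \cite{Kot}, all the metrics $g(t)$ have the same Killing fields. For such a field we put $\|V\|_t=\sup|V|_{g(t)}$. This is non-increasing in $t$ because $\Ric\ge0$, and $\|V\|_{2t}\le C\|V\|_t$. The aim of this section is to find a Killing field with $\|\xi\|_t=\tau^{o(1)}$. We first estimate the rate of collapse.

\begin{Lemma}\label{volume}
We have $v(t)\le\tau^{-1/2+o(1)}$.
\end{Lemma}
\begin{proof}
Since $v\to0$, Theorem~\ref{PT} gives $\tau\min\Ric\to0$. Fix $\Lambda>1$. Given $t\ll0$, let $u=(4\pi\tau)^{-n/2}e^{-f}$ be as in (b), with $t_0=t/\Lambda$. By (b), Perelman's entropy $\mathcal W=\int(\tau(R+|\nabla f|^2)+f-n)u\,d\mu$ satisfies $|\mathcal W-\log v|\le C$, with $C$ independent of $\Lambda$.

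In any blow-down, $\Ric$ has a kernel at every time. By the strong maximum principle, the blow-down locally splits off a static flat factor. The derivative of $u$ along this factor vanishes at time $-1/\Lambda$, and hence at all earlier times. So $\Ric+\nabla^2f$ has a null vector at every point of the blow-down. It follows that on $[t,t/\Lambda]$,
\[
\frac{d\mathcal W}{dt}=2\tau\int_M\Big|\Ric+\nabla^2f-\frac{g}{2\tau}\Big|^2u\,d\mu\ \ge\ \frac{1-o(1)}{2\tau}.
\]
Therefore $v(t)\le C\Lambda^{-1/2}v(t/\Lambda)$ for $t\le t(\Lambda)$, with $C$ independent of $\Lambda$. We iterate this, and then let $\Lambda\to\infty$.
\end{proof}

Since the collapse is polynomial, the approximate symmetries of Theorem~\ref{CFG} have errors smaller than every power of $\tau$. Following Brendle \cite{Br}, we transport them by a heat equation.

\begin{Lemma}\label{killing}
We have $v(t)=\tau^{-1/2+o(1)}$. For each $t\ll0$ there is a Killing field $V_t\ne0$ with $\|V_t\|_t\le\tau^{o(1)}\|V_t\|_{-1}$.
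\end{Lemma}
\begin{proof}
Fix $0<\epsilon<1/(4n)$ and a sequence $t_i\to-\infty$. It suffices to find, along a subsequence, Killing fields $V$ with
\begin{equation}\label{goal}
\|V\|_{-1}\ge c,\qquad \|V\|_{t_i}\le C\tau_i^{1/2+n\epsilon}v(t_i)+o(1).
\end{equation}
Indeed, $\|V\|_{t_i}\ge\|V\|_{-1}$ then bounds $v$ from below, and the second claim follows from Lemma~\ref{volume}.

Apply Theorem~\ref{CFG} to $g_i=\tau_i^{-1}g(t_i)$. By (c), the inner products at different points define uniformly equivalent norms $|\cdot|$ on the Lie algebra. Let $Y_1,\dots,Y_k$ realize the successive minima of the lattice. By Minkowski's second theorem $\prod|Y_j|\le Cv(t_i)$, and $|c_jY_j|\le C|\sum c_lY_l|$ for all real $c_l$. Let $T'$ be the subtorus generated by those $Y_j$ with $|Y_j|\le\tau_i^{-\epsilon}$. It is non-trivial, and its lattice $\Gamma'$ has covolume at most $C\tau_i^{n\epsilon}v(t_i)$, which tends to zero.

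The flow $\phi_s$ of $Y_j$ has period one and preserves $g_i'$. Each $s$-derivative of $\phi_s^*g_i$ has mean zero over a period, so it is bounded by the next derivative. Hence $\|L_{Y_j}g_i\|_{C^l}\le\|L_{Y_j}^Ng_i\|_{C^l}\le C_{N,l}|Y_j|^N$ for every $N$. Consequently, for every $Y$ in the Lie algebra $\ft'$ of $T'$,
\begin{equation}\label{super}
\|L_Yg_i\|_{C^l}\le C_{N,l}\,\tau_i^{-N}|Y|\qquad\text{for all }N,l .
\end{equation}

Choose a point $p$ whose $T'$-orbit has dimension at most one, with isotropy algebra $\ft'_p$. The isotropy representation embeds $\exp\ft'_p$ in $SO(n)$, so $\Gamma'\cap\ft'_p$ has covolume at least $c$. Thus $\ft'_p$ has codimension one. Let $Z\in\Gamma'$ generate $\Gamma'/(\Gamma'\cap\ft'_p)$, and let $Y$ be its component orthogonal to $\ft'_p$. Then $|Y|\le C\tau_i^{n\epsilon}v(t_i)$. The orbit of $Y$ through $p$ is that of $Z$, so it is non-constant and has period one. On the fixed manifold $(M,g(-1))$, a vector field with such an orbit has $C^1$ norm at least $c$.

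Now solve $\partial_tW=\Delta W+\Ric(W)$ with $W(t_i)=Y$. Then $k=L_Wg$ solves the Lichnerowicz heat equation \cite{Br}, and $\partial_tW=\operatorname{div}k-\frac12\nabla\operatorname{tr}k$. By (\ref{typeI}), the growth of $k$ on $[t_i,-1]$ is bounded by a fixed power of $\tau_i$, and so is the ratio of the $C^l$ norms of any two of the metrics $g(t)$. By (\ref{super}), both $k(-1)$ and $W(-1)-Y$ are $O(\tau_i^{-N})$ in $C^l$ for all $N$ and $l$.

Let $V$ be the $L^2$ projection of $W(-1)$ to the Killing fields of $g(-1)$. The elliptic estimate for the Killing operator of this fixed metric gives $V-Y=O(\tau_i^{-N})$ in $C^1$. This proves (\ref{goal}).
\end{proof}

\begin{prop}\label{reeb}
There is a nowhere vanishing Killing field $\xi$ with $\|\xi\|_t=\tau^{o(1)}$. It is unique up to scaling and isometries.
\end{prop}
\begin{proof}
Let $\ft$ be the Lie algebra of a maximal torus of isometries. After conjugating, we may assume $V_t\in\ft$. If a Killing field $Y$ vanishes at a point, then $|\nabla Y|$ at that point is determined by the eigenvalues of the linearization of $Y$, and does not depend on $t$. By (c),
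\begin{equation}\label{iso}
C^{-1}\tau^{1/2}\|Y\|_{-1}\le\|Y\|_t\le C\tau^{1/2}\|Y\|_{-1}.
\end{equation}
Choose $p$ with orbit of dimension at most one. By (\ref{iso}) we have $V_t\notin\ft_p$, so $\ft_p$ has codimension one. Fix $Z\in\ft\setminus\ft_p$, and let $Z_t$ minimize $\|\cdot\|_t$ on $Z+\ft_p$.

Write $V_t=cZ_t+Y$ with $Y\in\ft_p$. Then $\|cZ_t\|_t\le\|V_t\|_t$, so $\|Y\|_t\le2\|V_t\|_t$. By (\ref{iso}), $\|Y\|_{-1}=o(1)\|V_t\|_{-1}$. It follows that $\|Z_t\|_t\le\tau^{o(1)}\|Z_t\|_{-1}$. For $t'\in[2t,t]$ we have $\|Z_{t'}\|_t\le\|Z_{t'}\|_{t'}\le\|Z_t\|_{t'}\le C\|Z_t\|_t$. Applying (\ref{iso}) to $Z_{t'}-Z_t$ gives
\[
\|Z_{t'}-Z_t\|_{-1}\le\tau^{-1/2+o(1)}\|Z_t\|_{-1}.
\]
Summing over dyadic intervals, we see that $Z_t$ converges to some $\xi\in Z+\ft_p$, and that $\|\xi-Z_t\|_{-1}\le\tau^{-1/2+o(1)}$. By (\ref{iso}) again, $\|\xi\|_t=\tau^{o(1)}$, and $\xi$ has no zeros. The elements of $\ft$ with at most this growth form a subspace which meets $\ft_p$ trivially. This gives uniqueness.
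\end{proof}

\section{The Transverse Entropy Functional}

Let $u=(4\pi\tau)^{-m}e^{-f}$ be a positive basic solution of the conjugate heat equation with mass one. We define
\[
\mathcal W^T=\int_M\Big(\tau(R+|\nabla f|^2)+f-2m-\log|\xi|^2\Big)u\,d\mu .
\]
The restriction to basic functions and the transverse normalization are those of Collins \cite{Col}. The last term accounts for the varying length of the leaves. Related functionals for Ricci flows with abelian symmetry were introduced by Lott \cite{Lott2}.

\begin{prop}\label{mono}
Put $E=\Ric+\nabla^2f-g^T/(2\tau)$. Then $\dfrac{d}{dt}\mathcal W^T=2\tau\displaystyle\int_M|E|^2u\,d\mu$.
\end{prop}
\begin{proof}
Let $e=\xi/|\xi|$ and $\psi=\log|\xi|$. In terms of Perelman's entropy of the same density,
\[
\mathcal W^T=\mathcal W+\tfrac12\log(4\pi\tau)+1-2\int_M\psi u\,d\mu .
\]
We have $|E-e\otimes e/(2\tau)|^2=|E|^2-E(e,e)/\tau+1/(4\tau^2)$. Perelman's formula therefore gives
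\[
\frac{d}{dt}\Big(\mathcal W+\tfrac12\log\tau\Big)=2\tau\int_M|E|^2u\,d\mu-2\int_ME(e,e)u\,d\mu .
\]
Now $\Ric(e,e)=-\partial_t\psi$. Since $f$ is basic and $\nabla_ee=-\nabla\psi$, we also have $\nabla^2f(e,e)=\langle\nabla f,\nabla\psi\rangle$. Integrating by parts, $\int E(e,e)u=-\int(\partial_t\psi-\Delta\psi)u=-\frac{d}{dt}\int\psi u$.
\end{proof}

\begin{prop}\label{asymp}
After scaling $\xi$, there are $w\in\Delta_m$, times $t_i\to-\infty$ and diffeomorphisms $\varphi_i$ with $\varphi_i^*\xi=\xi_w$ such that
\[
\varphi_i^*\big(\tau_i^{-1}g(t_i)\big)=g_{h_i,\ell_i},\qquad \ell_i=\tau_i^{-1/2}\|\xi\|_{t_i}\to0,\qquad\|h_i\|\to0 .
\]
\end{prop}
\begin{proof}
\emph{Step 1. The choice of times.} Let $u$ be as in (b), with $t_0=-1$. It is basic. By (b), Lemma~\ref{killing} and Proposition~\ref{reeb},
\[
\mathcal W^T\ge\log\big(\tau^{-m}\Vol\big)-2\log\|\xi\|_t-C\ge-o(\log\tau).
\]
Also $(\partial_t-\Delta)|\xi|^2=-2|\nabla\xi|^2$, so $\frac{d}{dt}\int|\xi|^2u=-2\int|\nabla\xi|^2u$. Together with Proposition~\ref{mono}, this yields
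\[
\int_t^{-1}\Big(\tau^2\int_M|E|^2u\,d\mu+\frac{\tau\int_M|\nabla\xi|^2u\,d\mu}{\int_M|\xi|^2u\,d\mu}\Big)\frac{dt}{\tau}=o(\log|t|).
\]
Choose $t_i\to-\infty$ along which the expression in parentheses tends to zero. By (a) and (c), in the metrics $\tau_i^{-1}g(t_i)$ the field $\xi$ is asymptotically parallel, $|\xi|/\sup|\xi|\to1$, and $E\to0$, all with derivatives.

Let $\hg_i=\tau_i^{-1}g^T(t_i)$. By O'Neill's formulas, $\hg_i$ has bounded curvature with all derivatives, its curvature operator is at least $-o(1)$, and it satisfies (\ref{soliton}) up to $o(1)$. In a blow-down, $\Ric\ge\frac12$ on $\xi^\perp$ at a maximum of $f$, and the rank of $\Ric$ is constant in space. Hence, along a subsequence, $\Ric(\hg_i)\ge c>0$.

\emph{Step 2. Transverse non-collapsing.} Let $\eta_i$ be a connection form with $d\eta_i$ harmonic for $\hg_i$. It is not closed, by (\ref{gysin}). Fix a small $\delta>0$, and choose $c_i>0$ so that $F_i=c_id\eta_i$ has $\sup|F_i|=\delta$. The forms $F_i$ have bounded derivatives by elliptic regularity. The Bochner formula and (a) give $\nabla F_i\to0$, so $|F_i|\to\delta$ uniformly.

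The metric $G_i=\hg_i+c_i^2\eta_i^2$ has bounded curvature with all derivatives. Its Ricci curvature is a positive multiple of $|F_i|^2$ on the unit vertical vector, and it is $\Ric(\hg_i)+O(\delta^2)$ on horizontal vectors. The mixed components vanish because $F_i$ is co-closed. So $\Ric(G_i)\ge c'>0$. By Myers' theorem and Theorem~\ref{PT}, a subsequence of $(M,G_i,\xi/c_i)$ converges smoothly, modulo diffeomorphisms, to a sphere with a unit Killing field $\xi_\infty$. Since $c_i^{m+1}I(\xi)\to\pm I(\xi_\infty)\neq0$, the numbers $c_i$ have a positive limit.

\emph{Step 3. Fixing the Reeb field.} The closure of the flow of $\xi$ is a torus which preserves every $G_i$. Its Lie algebra is spanned by $\xi$ and the isotropy algebra of a circle orbit. Both give uniformly bounded Killing fields of $G_i$, as in (\ref{iso}). So the torus actions subconverge. By \cite{GK} they are conjugate to the limit action by diffeomorphisms which tend to the identity. We may therefore assume that $\xi$ is fixed and that $\hg_i$ converges smoothly. The limit is a transverse soliton with non-negative curvature operator. By Lemma~\ref{kahler} we may take it to be $\hg_w$, with $\xi=\xi_w$.

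\emph{Step 4. The leaves.} Write $\tau_i^{-1}g(t_i)=\hg_i+(1+a_i)(\ell_i\theta_w+\beta_i)^2$. Then $a_i\to0$. As $\xi$ is asymptotically parallel, $d(\ell_i\theta_w+\beta_i)\to0$, and so $d\beta_i\to0$. Flowing along $\xi$ for a time given by a basic function changes $\beta_i$ by an arbitrary exact basic form, and changes nothing else. So we can make $\beta_i$ co-closed. Since $H^1_B=0$, we then have $\beta_i\to0$.
\end{proof}

\section{The Linearized Flow and the Curvature Operator}

In this section $w$ is fixed, all tensors are basic, and all operators are those of $\hg$. Let $\Phi_t$ be generated by the horizontal lift of $\nabla f/|t|$, with $\Phi_{-1}=\mathrm{id}$. Then $\hg(t)=|t|\Phi_t^*\hg$ is a transverse K\"ahler-Ricci flow. Put $s=-\log|t|$ and $\Delta_f=\Delta-\nabla_{\nabla f}$. The solution of the Lichnerowicz heat equation of $\hg(t)$ with value $H$ at $t=-1$ is $|t|\Phi_t^*(e^{s\cL}H)$, where
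\[
\cL H=\Delta_fH+2\Rm(H).
\]
The operator $\cL$ is self-adjoint on $L^2(e^{-f}d\mu)$ with discrete spectrum, and $\cL\Ric=\Ric$. The semigroup preserves the space of Lie derivatives $L_V\hg$, and it preserves the Hermitian and anti-Hermitian tensors. On Hermitian tensors, viewed as $(1,1)$-forms, the Lichnerowicz heat equation is the Hodge heat equation. Let $\Pi$ be the orthogonal projection onto the complement of $\Ric$ and the Lie derivatives. It commutes with $\cL$.

\begin{Lemma}\label{top}
The largest eigenvalue of $\cL$ is $1$, and it is simple.
\end{Lemma}
\begin{proof}
Since the sectional curvature is non-negative, $e^{s\cL}$ preserves non-negative tensors. Let $\cL H=\mu H$, and let $c$ be least with $-c\Ric\le H\le c\Ric$. Applying $e^{s\cL}$ gives $\mu\le1$. If $\mu=1$, one of the non-negative eigentensors $c\Ric\pm H$ has a null vector. Its null space is parallel by the strong maximum principle. It therefore vanishes, because the holonomy is irreducible.
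\end{proof}

The kernel $\mathcal N$ of the curvature operator of $\hg$ is the real part of $\Lambda^{2,0}\oplus\Lambda^{0,2}$. Let $\cA(H)$ be the restriction to $\mathcal N$ of the first variation of the curvature tensor in the direction $H$. The terms of order zero drop out on $\mathcal N$. Up to a constant factor,
\begin{equation}\label{Aformula}
\cA(H)(\sigma,\sigma')=\sigma^{ab}\sigma'^{cd}\nabla_a\nabla_cH_{bd}.
\end{equation}
Note that $\cA(L_V\hg)=(L_V\Rm)|_{\mathcal N}=0$, because $\mathcal N$ is parallel and is annihilated by $\Rm$. The sign of the curvature enters through the next lemma.

\begin{Lemma}\label{sign}
If $h$ and $\ell$ are small and $g_{h,\ell}$ has non-negative curvature operator, then
\[
\|\cA(H)\|_{L^1}\le C(\|h^\circ\|+\ell)^2.
\]
\end{Lemma}
\begin{proof}
On horizontal bivectors, the curvature of $g_{h,\ell}$ differs from that of $\hg+H$ by terms quadratic in $\ell d\theta+d\beta$. On $\mathcal N$, the curvature of $\hg+H$ is $\cA(H)+O(\|H\|_{C^2}^2)$. Hence $\cA(H)\ge-C(\|h^\circ\|+\ell)^2$ as a quadratic form. By (\ref{Aformula}) its trace is a divergence, and so has integral zero. These two facts give the estimate.
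\end{proof}

\begin{prop}\label{modes}
If $H\in C^2$ and $\cA(H)=0$, then $\Pi H$ is orthogonal to every eigentensor of $\cL$ with non-negative eigenvalue.
\end{prop}
\begin{proof}
The $(0,4)$ component of (\ref{Aformula}) involves only the anti-Hermitian part of $H$. By Lemma~\ref{calabi} in the appendix, its vanishing implies that this part agrees with that of some $L_V\hg$. Subtracting $L_V\hg$, we may assume that $H$ is Hermitian. We view it as a $(1,1)$-form $\sigma$. The $(2,2)$ component of (\ref{Aformula}) then says that $\partial\dbar\sigma=0$. This condition is preserved by the Hodge heat equation, hence by $e^{s\cL}$, and hence by the spectral projections of $\cL$. So we may assume that $\sigma$ is an eigentensor with eigenvalue $\mu\ge0$, and we must show that $\Pi\sigma=0$. By Lemma~\ref{top} we may also assume $\mu<1$. The form $\sigma(t)=|t|^{1-\mu}\Phi_t^*\sigma$ solves the Hodge heat equation.

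We claim that $\sigma$ is closed. By the $\partial\dbar$-lemma, $\dbar\sigma=\partial B$ for a $(0,2)$-form $B$. The operator $\partial$ is injective on $(0,2)$-forms, since $\Ric>0$ excludes holomorphic $2$-forms. It commutes with the Hodge Laplacian, so $B(t)=|t|^{1-\mu}\Phi_t^*B$ also solves the Hodge heat equation. On $(0,2)$-forms the Weitzenb\"ock term is the action of $\Ric$, and it cancels the derivative of the metric. Thus
\[
(\partial_t-\Delta)|B(t)|^2=-2|\nabla B(t)|^2 .
\]
But $\sup|B(t)|=|t|^{-\mu}\sup|B|$ is non-decreasing. By the strong maximum principle $B$ is parallel. Hence $\dbar\sigma=0$, and the claim follows because $\sigma$ is real.

The class of $\sigma(t)$ is constant in time and is proportional to $|t|^{1-\mu}$, so it is zero. Thus $\sigma=\sqrt{-1}\partial\dbar\phi$, and after adding a constant $\Delta_f\phi=-(1-\mu)\phi$. The weighted Poincar\'e inequality in the appendix of \cite{Col} says that the first non-zero eigenvalue of $-\Delta_f$ is at least $1$. The Bochner formula given there shows that equality forces $\nabla^{1,0}\phi$ to be holomorphic. So either $\phi=0$, or $\mu=0$ and $\nabla^2\phi$ is Hermitian. In both cases $H$ is a multiple of $\nabla^2\phi$, which is a Lie derivative.
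\end{proof}

\begin{corollary}\label{linear}
There are $\gamma>0$ and $C$ such that for each $S\ge1$, in the $C^{2,\alpha}$ norm,
\[
\|\Pi e^{S\cL}H\|\le Ce^{(1-\gamma)S}\|H\|,\qquad
\|\Pi e^{S\cL}H\|\le Ce^{-\gamma S}\|H\|+C_S\|\cA(H)\|_{L^1}.
\]
\end{corollary}
\begin{proof}
The first estimate follows from Lemma~\ref{top} and parabolic smoothing. Let $P$ be the finite rank projection onto the eigentensors with non-negative eigenvalue. For every $\epsilon>0$ we have $\|P\Pi H\|\le\epsilon\|H\|+C_\epsilon\|\cA(H)\|_{L^1}$. Otherwise a normalized sequence would subconverge in $C^2$ to a tensor contradicting Proposition~\ref{modes}. The remaining part of $\Pi H$ decays exponentially. Taking $\epsilon=e^{-(1+\gamma)S}$ gives the second estimate.
\end{proof}

\section{Bounds along the Ricci Flow}

We now follow the flow from $g_{h,\ell}$ until its transverse size has dropped by a fixed factor, and then rescale.

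\begin{prop}\label{map}
There are $C_1,\gamma>0$, depending only on $w$, with the following property. For each $\Lambda\ge4$ there is a $T^{m+1}$-equivariant $C^2$ map $\cR(h,\ell)$ from a neighborhood of $(0,0)$ in $X\times\R$ to $X$, with image bounded in every $C^l$, such that:
\begin{enumerate}
\item[(i)] If $h$ is smooth and $\ell>0$, the Ricci flow starting at $g_{h,\ell}$ exists for a time $1-\Lambda^{-1}+O(\|h\|+\ell)$. During this time its curvature is at most $C_\Lambda$, its transverse volume strictly decreases, and $|\nabla\xi|\le C_\Lambda(\|h\|+\ell)|\xi|$. At the end it is isometric, by a diffeomorphism preserving $\xi$, to
\[
\Lambda^{-1}g_{h',\ell'},\qquad h'=\cR(h,\ell),\quad\ell'=\Lambda^{1/2}\ell ,
\]
and $g_{h',\ell'}$ has the transverse volume of $\hg$.
\item[(ii)] $\cR(\bar a,0)=\bar a$ for constant $\bar a$.
\item[(iii)] The derivative $D=D_h\cR(0,0)$ satisfies
\[
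\|Dh\|\le C_1\Lambda^{1-\gamma}\|h\|,\qquad
\|Dh-\bar a\|\le C_1\Lambda^{-\gamma}\|h\|+C_\Lambda\|\cA(H)\|_{L^1}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Solve the Ricci-DeTurck flow with background $\hg(t)+\ell^2\theta^2$ and initial metric $g_{h,\ell}$ at $t=-1$. Write the solution as $g^T(t)+(1+a(t))(\ell\theta+\beta(t))^2$. Locally $\theta=dz+\vartheta$ with $\vartheta$ basic, and in the coordinate $z'=\ell z$ we have $\ell\theta=dz'+\ell\vartheta$. So $(g^T,\beta,a)$ satisfies a transversely parabolic quasilinear system whose coefficients are smooth in $\ell$, including at $\ell=0$.

For $(h,\ell)=(0,0)$ the solution is $(\hg(t),0,0)$. By the implicit function theorem in parabolic H\"older spaces, for $(h,\ell)$ near zero the solution exists on $[-1,-1/(2\Lambda)]$ and depends smoothly on $(h,\ell)$. For $t>-1$ this holds in every $C^l$. There is a unique time $t^*(h,\ell)$ near $t_1=-1/\Lambda$ at which the transverse volume equals that of $\hg(t_1)$.

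Put $S=\log\Lambda$, and write $e^{S\cL}H=\Pi e^{S\cL}H+c\Ric+L_V\hg$, with $V$ orthogonal to the transverse Killing fields. Then $V$ is smooth and depends linearly on $H$. Let $\Psi$ be the time one flow of the horizontal lift of $-V$. We define $h'$ by
\[
g_{h',\ell'}=\Lambda\,\Psi^*(\Phi_{t_1}^{-1})^*g(t^*).
\]
These diffeomorphisms preserve $\xi$ and change $\theta$ by a basic form. So $h'$ is $C^2$ in $(h,\ell)$, including at $\ell=0$. Properties (i) and (ii) follow from the construction.

The linearized system at $(0,0)$ is the Lichnerowicz heat equation of the local product $\hg(t)+dz'^2$. After rescaling, it acts on $H$ by $\cL$, and on $\beta$ and $a$ by $\Delta_f$. The variation of $\Psi$ removes $L_V\hg$, and the variation of $t^*$ adds a multiple of $\Ric$. Hence
\[
Dh=\big(\Pi e^{S\cL}H+c'\Ric,\ e^{S\Delta_f}\beta,\ e^{S\Delta_f}a\big).
\]
By the volume constraint, the trace of the first component has integral zero, and so $|c'|\le C\|\Pi e^{S\cL}H\|$. Since there are no parallel $1$-forms, $e^{S\Delta_f}\beta$ and $e^{S\Delta_f}a-\bar a$ decay exponentially in $S$. Now (iii) follows from Corollary~\ref{linear}, after decreasing $\gamma$.
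\end{proof}

Fix $\Lambda\ge4$ with $C_1\Lambda^{-\gamma}\le\frac14$. The next lemma says that the soliton is stable among metrics with non-negative curvature operator.

\begin{Lemma}\label{stable}
There are $C_2,\delta>0$ with the following property. Suppose that $g_{h,\ell}$ is smooth, with non-negative curvature operator, and that $\|h\|\le\delta$. Then the iterates $(h^{(j)},\ell^{(j)})$ of $(h,\ell)\mapsto(h',\ell')$ are defined as long as $\ell^{(j)}\le\delta$, and
\[
\|h^{(j)}\|\le2\|h\|+C_2\ell^{(j)} .
\]
\end{Lemma}
\begin{proof}
By (ii) and Taylor's formula, $h'=\bar a+Dh^\circ+O(\|h\|\,\|h^\circ\|+\ell)$. We apply (iii) to $h^\circ$, and use Lemma~\ref{sign}. If $\|h\|$ and $\ell$ are small, we obtain
\[
\|h'^\circ\|+|\bar a'-\bar a|=\|h'-\bar a\|\le\tfrac12\|h^\circ\|+C\ell .
\]
The curvature condition is preserved by the flow \cite{Ham86}, and $\ell'\ge2\ell$. By induction, $\|h^{(j)\circ}\|\le2^{-j}\|h^\circ\|+C\ell^{(j)}$. Summing the increments of the mean gives $|\bar a^{(j)}-\bar a|\le\|h^\circ\|+2C\ell^{(j)}$. For small $\delta$ these bounds keep the iterates in the region where the estimate holds.
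\end{proof}

Fix a small $\lambda_0<\delta$, and put $\lambda_j=\Lambda^{-j/2}\lambda_0$. We can now construct the solutions.

\begin{proof}[Proof of Theorem~\ref{exist}]
The metric $g_{0,\ell}=\hg+\ell^2\theta^2$ is homothetic to a Sasaki metric. Its curvature operator is therefore
\[
\Rm(\hg)+c\,\ell^2(\mathrm{Id}-\Rm_{FS}).
\]
Here $c>0$, and $\Rm_{FS}$ is the algebraic K\"ahler curvature operator on $Q$ with holomorphic sectional curvature $4$. By Lemma~\ref{kahler}, this is positive for small $\ell$.

We iterate from $(0,\lambda_N)$ and let $N\to\infty$. By Lemma~\ref{stable} and the $C^l$ bounds, a diagonal subsequence gives $T^{m+1}$-invariant $h_j$, $j\ge0$, with
\[
h_{j-1}=\cR(h_j,\lambda_j),\qquad\|h_j\|\le C_2\lambda_j .
\]
The metrics $\lambda_j^{-2}g_{h_j,\lambda_j}$ have non-negative curvature operator. By (i) they are, up to equivariant diffeomorphisms, the time slices $g_w(t_j)$ of a single Ricci flow. Moreover $t_{j-1}-t_j=\lambda_j^{-2}(1-\Lambda^{-1}+O(\lambda_j))$, so that $|t_j|\lambda_j^2\to1$. Thus $g_w$ is ancient and of Type I.

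On $[t_j,t_{j-1}]$, the rescaled Ricci-DeTurck solution is within $O(\lambda_j)$ of the background. This gives the stated asymptotics. In particular $v(t)\to0$, so $g_w$ is not symmetric, and its curvature operator is positive by Lemma~\ref{reduce}.

If $g_w$ and $g_{w'}$ are equivalent, then Proposition~\ref{reeb} shows that $\xi_w$ is conjugate to a multiple of $\xi_{w'}$. The dimensions of the fixed point sets of the maps $\exp(s\xi_w)$ determine the weights up to order. Since $\sum w_j=\sum w_j'=1$, the weights agree up to a permutation. The converse follows from Proposition~\ref{unique} below.
\end{proof}

\begin{prop}\label{unique}
Two solutions which satisfy the conclusion of Proposition~\ref{asymp} with the same $w$ are equivalent.
\end{prop}
\begin{proof}
\emph{Step 1. The length of $\xi$ is bounded.} Let $g$ be one of the solutions, extended to its maximal interval, and put $L_i=\|\xi\|_{t_i}$. Iterate from $(h_i,\ell_i)$ until $\ell$ lies in $[\lambda_1,\lambda_0]$, and let $t_i^*$ be the corresponding time. By Lemma~\ref{stable}, $g(t_i^*)$ is isometric to $L_i^2\ell^{-2}g_{h,\ell}$ with $h$ small. So $\|\xi\|_{t_i^*}\ge L_i/2$, and the curvature at time $t_i^*$ is at least $cL_i^{-2}$ somewhere. The Type I bound gives $-t_i^*\le CL_i^2$. By Proposition~\ref{reeb}, $L_i\le C(1+L_i^2)^{1/4}$. Hence $L_i$ is bounded. We rescale $g$ so that $\|\xi\|_t\to1$ as $t\to-\infty$.

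\emph{Step 2. A first order estimate.} Say that $h$ \emph{represents $g$ at level $j$} if some time slice of $g$ is isometric to $\lambda_j^{-2}g_{h,\lambda_j}$ by a diffeomorphism preserving $\xi$. Pass to a subsequence, and apply Proposition~\ref{map} once with a suitable factor in $[\Lambda,\Lambda^2]$. We may then assume that $\ell_i/\lambda_{N_i}\to1$ for some $N_i\to\infty$. Constant factors tending to $1$ can be absorbed into $h_i$. Thus $g$ is represented at level $N_i$ by tensors tending to zero.

By Lemma~\ref{stable}, $g$ is represented at every level $j$ by some $h$ with $\|h\|\le2C_2\lambda_j$. By (i), the time $s_j$ of level $j$ is determined by the transverse volume, so it does not depend on the starting level.

We have $(\partial_t-\Delta)|\xi|^2=-2|\nabla\xi|^2$. By (i) and the maximum principle, $\min|\xi|^2$ decreases by at most $C\lambda_j^2$ on $[s_j,s_{j-1}]$. Since $|\xi|\le1$ and $\min|\xi|\to1$, summing over the earlier levels gives
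\begin{equation}\label{asmall}
\sup|a|\le C\lambda_j^2\quad\text{at level }j .
\end{equation}

\emph{Step 3. Comparison of two solutions.} Let $\tilde g$ be the second solution, normalized in the same way. Choose representatives $h_N,\tilde h_N$ at level $N$, of norm at most $2C_2\lambda_N$. Their iterates $h_j,\tilde h_j$ at the levels $j\le N$ have norm at most $5C_2\lambda_j$. Put $d_j=h_j-\tilde h_j$. As $\cR$ is $C^2$,
\[
d_{j-1}=Dd_j+O(\lambda_j\|d_j\|).
\]
By Lemma~\ref{sign}, $\cA(H_j)$ and $\cA(\tilde H_j)$ are both $O(\lambda_j^2)$ in $L^1$. The second estimate in (iii) and (\ref{asmall}) give $\|d_{j-1}\|\le\frac14\|d_j\|+C\lambda_j^2$. Therefore
\[
\|d_j\|\le C\lambda_N+C\lambda_j^2 ,
\]
with $C$ independent of $N$ and $j$. If $\lambda_0$ is small, the first estimate in (iii) gives $\|d_{j-1}\|\le\frac12\Lambda\|d_j\|$. Combining the two,
\[
\|d_0\|\le(\Lambda/2)^j\big(C\lambda_N+C\Lambda^{-j}\lambda_0^2\big).
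\]
We let $N\to\infty$, and then $j\to\infty$. It follows that $g(s_0)$ and $\tilde g(\tilde s_0)$ are $(1+\epsilon)$-bi-Lipschitz for every $\epsilon>0$, so they are isometric. By forward and backward uniqueness \cite{Kot}, the two flows are equivalent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}]
By Lemma~\ref{reduce}, it suffices to consider a solution $g$ on $S^{2m+1}$ with positive curvature operator and $v(t)\to0$. Proposition~\ref{asymp} attaches a weight $w$ to $g$. By construction, $g_w$ satisfies the conclusion of that proposition with the same weight. Proposition~\ref{unique} shows that $g$ is equivalent to $g_w$.
\end{proof}

\begin{remark}
In Lemma~\ref{sign} we test the curvature on all of $\mathcal N$, including bivectors which are not decomposable. This is what controls the $(0,4)$ component of $\cA$. The argument therefore does not extend as it stands to solutions which are only weakly PIC2.
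\end{remark}

\section{Appendix}

Here we prove the lemma used in Proposition~\ref{modes}. Let $\mathcal T=Q^{1,0}$ be the transverse holomorphic tangent bundle of $(S^{2m+1},\xi_w)$. We write $H^q_B$ for the cohomology of the basic $(0,q)$-forms with values in a foliated holomorphic bundle.

\begin{Lemma}\label{vanish}
We have $H^1_B(\mathcal T)=H^1_B(\Lambda^2\mathcal T)=0$.
\end{Lemma}
\begin{proof}
For $\lambda\in\R$, let $\mathcal O(\lambda)$ be the foliated line bundle whose local basic holomorphic sections are the holomorphic functions on $\C^{m+1}$ which are $w$-homogeneous of degree $\lambda$. It is positive for $\lambda>0$. Put $\mathcal E=\bigoplus\mathcal O(w_j)$. The weighted Euler field gives exact sequences
\[
0\to\mathcal O\to\mathcal E\to\mathcal T\to0,\qquad
0\to\mathcal T\to\Lambda^2\mathcal E\to\Lambda^2\mathcal T\to0 .
\]
They have $\xi$-invariant smooth splittings, so they induce long exact sequences in basic cohomology. Since $\det\mathcal T=\mathcal O(1)$, the transverse Kodaira vanishing theorem gives $H^q_B(\mathcal O(\lambda))=0$ for $q\ge1$ and $\lambda\ge0$. The first sequence then gives $H^q_B(\mathcal T)=0$ for all $q\ge1$, and the second gives $H^1_B(\Lambda^2\mathcal T)=0$.
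\end{proof}

The next statement is an anti-holomorphic version of the Saint-Venant compatibility condition. In it, every index is of type $(0,1)$, and we omit the bars. Covariant derivatives in these directions commute. The metric identifies $\Lambda^{0,p}$ with $\Lambda^p\mathcal T$, and $\nabla^{0,1}$ with $\dbar$.

\begin{Lemma}\label{calabi}
Let $\phi_{jl}$ be a basic symmetric tensor of class $C^2$, and put $K_{ijl}=\nabla_i\phi_{jl}-\nabla_j\phi_{il}$. If $\nabla_kK_{ijl}=\nabla_lK_{ijk}$, then $\phi_{jl}=\frac12(\nabla_j\zeta_l+\nabla_l\zeta_j)$ for a basic $(0,1)$-form $\zeta\in W^{3,2}$. In particular, $\phi+\bar\phi$ is the anti-Hermitian part of a Lie derivative of $\hg$.
\end{Lemma}
\begin{proof}
View $K$ as a $(0,1)$-form in the index $l$, with values in $\Lambda^2\mathcal T$. By hypothesis it is $\dbar$-closed. By Lemma~\ref{vanish} and Hodge theory, $K_{ijl}=\nabla_lB_{ij}$ for a skew tensor $B\in W^{2,2}$. As $\phi$ is symmetric, the cyclic sum of $K$ vanishes. Hence $\psi=\phi+B$ satisfies
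\[
\nabla_i\psi_{jl}-\nabla_j\psi_{il}=\nabla_lB_{ij}+\nabla_iB_{jl}+\nabla_jB_{li}=0 .
\]
So $\psi$ is a $\dbar$-closed $(0,1)$-form with values in $\mathcal T$. By Lemma~\ref{vanish} again, $\psi_{jl}=\nabla_j\zeta_l$. Taking the symmetric part completes the proof.
\end{proof}

\end{document}
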